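\documentclass{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\K}{\mathsf K}
\newcommand{\M}{\mathsf M}
\newcommand{\ts}{\mathsf t}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Oscillation of free entropy for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectral measure of a Wigner matrix with bounded entries need not satisfy a large deviation principle at speed $N^2$. For polynomials in several Wigner matrices, the principle fails for every nondegenerate entry law with lighter than Gaussian tails, in particular for Bernoulli matrices. For symmetric laws of this kind we deduce that the $\limsup$ and $\liminf$ variants of the associated free entropy differ, and that the first is not additive under freeness.
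\end{abstract}

\maketitle

\section{Introduction}

The free entropy of Voiculescu \cite{V1} measures, on the scale $e^{-N^2}$, the probability that independent Gaussian matrices of size $N$ approximate a given noncommutative distribution. It is defined with a $\limsup$, because the limit in $N$ is not known to exist. Its existence amounts to a large deviation principle. For one matrix this is the theorem of Ben Arous and Guionnet \cite{BAG}. For several matrices one has the bounds of Biane, Capitaine and Guionnet \cite{BCG}, and convergence for perturbative or convex potentials \cite{GMS,J1}; see \cite{GHR,J2} for recent accounts. Biane and Dabrowski \cite{BD} studied a concave version of free entropy. It too has a $\limsup$, a $\liminf$ and an ultrafilter variant, and they left open whether these agree.

The same question makes sense for Wigner matrices with any entry law $\nu$, and there it is a well known problem already for one matrix, see \cite{G}. For a class of laws with heavier than Gaussian tails, Bordenave and Caputo \cite{BC} proved a large deviation principle at a speed smaller than $N^2$, and families of heavy tailed matrices are treated in \cite{BGM}. For bounded entries, concentration of measure shows that the relevant speed is $N^2$. The largest eigenvalue of a Bernoulli matrix satisfies a large deviation principle at speed $N$ \cite{GH}, but to our knowledge the question at speed $N^2$ had not been decided for any nondegenerate bounded law.

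We answer it negatively, for real symmetric matrices. First, there is a centered law $\nu$, with a smooth compactly supported density, for which the spectral measure of a single Wigner matrix satisfies no large deviation principle at speed $N^2$. Even the free energy of the quartic model,
$$\frac1{N^2}\log\E\,e^{-\beta N\Tr(X^2-1)^2},$$
has no limit for a suitable $\beta>0$ (Theorem \ref{one}). Second, if several matrices are allowed, a similar oscillation occurs for \emph{every} nondegenerate law with lighter than Gaussian tails (Theorem \ref{several} and section \ref{variants}). This covers random signs, and Gaussian entries conditioned to lie in any bounded symmetric interval. For these laws the variants of free entropy, and those of its concavification, are different, and the $\limsup$ variant is not additive. Voiculescu's original question, for Gaussian matrices, is not settled here.

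Our main observation is that a typical realization of a rare event may depend on the arithmetic of $N$. Let $H$ be a symmetric Hadamard matrix, normalized to be orthogonal. The symmetric matrices which anticommute with $H$, and vanish wherever $H$ is positive, form a vector space. We show that it has asymptotically at most one sixth of the dimension of all symmetric matrices. This value is attained by Sylvester's matrices, and it can be approached only when $N$ is close to a power of two. An excess of dimension produces an exponential gain in probability, and a suitable choice of scales makes this gain larger than all the terms we cannot compute.

The identity behind this computation is the standard decomposition of the swap of two quantum registers into three controlled-not gates \cite{NC}. Its converse uses an argument on approximate subgroups in the spirit of \cite{F,BLR}. Special sizes are known to give exceptional ground states in deterministic spin models \cite{MPR}, and the first order theory of matrix algebras was recently shown not to converge \cite{AT,AG}. Neither result concerns probabilities of spectral events, and we do not use them.

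Section 2 fixes notation. In section 3 we define the entropies and reduce our conclusions to one inequality between free energies. Section 4 contains the rigidity result which detects powers of two. We apply it to one matrix in section 5, and to several matrices in section 6. Section 7 gives two extensions and the cases which remain open.

\section{Wigner matrices and trace states}

We write $\tr=\frac1N\Tr$, $\|x\|_p=(\tr|x|^p)^{1/p}$, and $\|x\|$ for the operator norm, or the largest operator norm in a tuple. The space $\Sym_N$ of real symmetric matrices has dimension
$$d=N(N+1)/2 .$$
Its scalar product, balls and singular values of linear maps all refer to $\|\cdot\|_2$. The \emph{coordinates} of $x\in\Sym_N$ are the numbers $\sqrt N x_{ij}$, $i\le j$. A \emph{pattern} is a symmetric matrix $\Delta$ with entries $\pm1$, and $x\circ\Delta$ denotes the entrywise product.

A Wigner matrix with law $\nu$ has independent coordinates with law $\nu$. We write $\PP_N$ for the distribution of a tuple $X=(X_1,\dots,X_n)$ of independent such matrices. The GOE matrix $G$ is the centered Gaussian element of $\Sym_N$ with $\E\,G_{ij}G_{kl}=(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})/N$. It has variance $2/N^2$ in every unit direction, so its distribution is invariant under linear isometries of $\Sym_N$.

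As in \cite{BD}, $\mathcal S^n_R$ is the compact convex set of tracial distributions of $n$ self-adjoint variables of norm at most $R$. A tuple with $\|X\|\le R$ defines a state $\tau_X(P)=\tr P(X)$, and a probability measure $\mu$ on such tuples has a barycenter $\tau_\mu$.

We collect four standard estimates.

\begin{lemma}\label{vol}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item[(i)] The unit ball of a Euclidean space of dimension $k$ is covered by $(3/\rho)^k$ balls of radius $\rho\le1$.
\item[(ii)] The set $\{x\in\Sym_N:\|x\|_1\le1\}$ is covered by $C^d$ balls of radius $1$.
\item[(iii)] In a subspace of $\Sym_N$ spanned by $k\ge d/3$ coordinates, a ball of radius $\rho$ has Lebesgue measure at most $(C\rho)^k$ in these coordinates. If $\rho\ge1$, it contains at most $(C\rho)^k$ points with integer coordinates.
\item[(iv)] If $x\in\Sym_N$ has independent centered coordinates of $L^4$ norm at most $\sigma$, then $\E\|x\|\le C\sigma$.
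\end{enumerate}
\end{lemma}

Parts (i) and (iii) are volume computations. Part (ii) follows from Sudakov's inequality \cite[Theorem 3.18]{LT}, since the Gaussian width of the set is $2^{-1/2}N\,\E\|G\|=O(N)$. Part (iv) is Lata\l a's bound \cite{L}, applied to the two triangular halves of $x$.

\section{Free entropy of a Wigner ensemble and its variants}

We use the sign convention of \cite{BD} for relative entropy, so that $\Ent(\mu|\PP_N)\le0$.

\begin{definition}
For $\tau\in\mathcal S^n_R$ let
\begin{align*}
\chi_{\nu,R}(\tau)&=\inf_{\mathcal O}\limsup_{N\to\infty}\frac1{N^2}\log\PP_N\big(\|X\|\le R,\ \tau_X\in\mathcal O\big),\\
\tilde\chi_{\nu,R}(\tau)&=\inf_{\mathcal O}\limsup_{N\to\infty}\frac1{N^2}\sup_{\mu:\,\tau_\mu\in\mathcal O}\Ent(\mu|\PP_N).
\end{align*}
Here $\mathcal O$ runs over the neighbourhoods of $\tau$, and $\mu$ is carried by $\{\|X\|\le R\}$. We denote by $\chi_\nu$ and $\tilde\chi_\nu$ the suprema over $R$. A $\liminf$ in place of the $\limsup$ defines $\underline\chi_\nu$ and $\underline{\tilde\chi}_\nu$, and a limit along a free ultrafilter $\omega$ defines $\chi^\omega_\nu$ and $\tilde\chi^\omega_\nu$.
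\end{definition}

For the GOE these are, up to a constant and a quadratic term, the real symmetric versions of the entropies of \cite{V1} and \cite{BD}. Conditioning $\PP_N$ on a convex neighbourhood shows that each variant of $\chi_\nu$ is at most the same variant of $\tilde\chi_\nu$.

For an integer $r\ge1$ and $0<\alpha<1/2$, put
$$\mathcal R_r=\{r2^k:k\ge1\},\qquad \mathcal N_{r,\alpha}=\{N:\dist(\log_2(N/r),\mathbb Z)\ge\alpha\}.$$
The following quantities are analogues of Hiai's pressure \cite{Hi}.

\begin{definition}
Let $P$ be a self-adjoint polynomial which is bounded above, in the sense that $P(X)\le K$ for some constant $K$ and all self-adjoint tuples $X$. Let $P(X)_+$ be the positive part of $P(X)$, and set
\begin{align*}
\pi^+&=\liminf_{N\in\mathcal R_r}\frac1{N^2}\log\E\big[e^{N\Tr P(X)}1_{\|X\|\le R}\big],\\
\pi^-&=\limsup_{N\in\mathcal N_{r,\alpha}}\frac1{N^2}\log\E\,e^{N\Tr P(X)_+}.
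\end{align*}
We call $P$ \emph{$(r,\alpha)$-resonant} for $\nu$ if $\pi^+\ge\pi^-+1$ for some $R$.
\end{definition}

The first integrand is smaller than the second, so the difference can only come from the sizes of the matrices.

\begin{proposition}\label{cons}
Let $P$ be $(r,\alpha)$-resonant for $\nu$.

\smallskip
{\sl $(1)$ (No large deviation principle)} The empirical spectral measure of $P(X)$ satisfies no large deviation principle at speed $N^2$ for the weak topology. If $n=1$, neither does that of $X$.

\smallskip
{\sl $(2)$ (No large $N$ limit)} Let $f_N(t)=N^{-2}\log\E\,e^{tN\Tr P(X)}$. Then $f_N(1)$ does not converge. For $t$ in a subset of $[0,1]$ of positive measure, the mean of $\tr P(X)$ under the probability proportional to $e^{tN\Tr P(X)}d\PP_N$ does not converge.

\smallskip
{\sl $(3)$ (The variants of entropy differ)} There is a state $\tau$ with $\chi_\nu(\tau)$ finite and
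$$\tilde\chi^\omega_\nu(\tau)\le\chi_\nu(\tau)-1\qquad\text{whenever }\mathcal N_{r,\alpha}\in\omega.$$
In particular $\underline\chi_\nu(\tau)\le\underline{\tilde\chi}_\nu(\tau)<\chi_\nu(\tau)\le\tilde\chi_\nu(\tau)$.
\end{proposition}

\begin{proof}
(1) The quantity $\tr P(X)_+$ is the integral of a bounded continuous function against either spectral measure. By Varadhan's lemma \cite{DZ}, a large deviation principle would make $N^{-2}\log\E\,e^{N\Tr P(X)_+}$ converge, and this would give $\pi^+\le\pi^-$.

(2) The first assertion is immediate. The mean in question is $f_N'(t)$, which lies between $\E\tr P(X)$ and $K$. The functions $f_N$ are convex and vanish at $0$, and $\E\tr P(X)$ is bounded for the centered laws with all moments that we consider. If $f_N'$ converged almost everywhere, $f_N(1)$ would converge by dominated convergence.

(3) There is $\tau\in\mathcal S^n_R$ with $\chi_{\nu,R}(\tau)+\tau(P)\ge\pi^+$. Otherwise each state would have a neighbourhood contributing to the integral at a rate strictly less than $\pi^+$, and finitely many of them would cover $\mathcal S^n_R$. On the other hand, Jensen's inequality gives, for every $\mu$,
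$$\Ent(\mu|\PP_N)+N^2\tau_\mu(P)\le\log\E\,e^{N\Tr P(X)}.$$
Hence $\tilde\chi^\omega_\nu(\tau)+\tau(P)\le\pi^-$.
\end{proof}

\section{A preliminary rigidity result}

\begin{lemma}\label{group}
Let $\mathcal G$ be a group of exponent two with an invariant pseudometric $\varrho$. Let $\mathcal A\subset\mathcal G$ be a nonempty finite set whose points are at mutual distance at least $1$, and let $0<\gamma<1/8$. Suppose that $\varrho(ab,\mathcal A)\le1/100$ for all but $\gamma^2|\mathcal A|^2$ pairs $(a,b)\in\mathcal A^2$. Then there is a power of two between $(1-\gamma)^2|\mathcal A|$ and $|\mathcal A|/(1-4\gamma)$.
\end{lemma}

\begin{proof}
Put $\eta=1/100$. Let $\mathcal B$ be the set of $a\in\mathcal A$ having at most $\gamma|\mathcal A|$ exceptional partners, so that $|\mathcal B|\ge(1-\gamma)|\mathcal A|$. Let $\Sigma=\mathcal B\mathcal B$. Multiplication by $a\in\mathcal B$ agrees, up to $\eta$, with a partial injection of $\mathcal A$ defined on at least $(1-\gamma)|\mathcal A|$ points. Composing two of these, we find for every $g\in\Sigma$ at least $(1-4\gamma)|\mathcal A|$ points $x\in\mathcal B$ such that
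\begin{equation}\label{move}
\varrho(gx,y)\le2\eta\quad\text{for some }y\in\mathcal B .
\end{equation}
Given $g,h\in\Sigma$, choose $x$ for which this holds for both, with images $y,y'$. Since $x^2=1$, we get $\varrho(gh,yy')\le4\eta$. Thus $gh$ is within $4\eta$ of $\Sigma$. Moreover $\varrho(g,h)$ is at most $4\eta$ if $y=y'$, and at least $1-4\eta$ otherwise.

It follows that $\varrho\le4\eta$ is an equivalence relation on $\Sigma$. Define $[g][h]$ as the class of any element of $\Sigma$ within $4\eta$ of $gh$. Different choices of representatives, or different bracketings of a triple product, give elements within $16\eta<1-4\eta$ of each other. The classes therefore form a group of exponent two, whose order is a power of two.

The map $(x,y)\mapsto[xy]$ sends $\mathcal B^2$ onto this group. By \eqref{move} each fiber has at least $(1-4\gamma)|\mathcal A|$ elements. It has at most $|\mathcal A|$ elements, since $x$ and $[xy]$ determine $y$.
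\end{proof}

For $N=2^k$, Sylvester's matrix $F$ has entries $F_{ij}=N^{-1/2}(-1)^{i\cdot j}$, where $i,j\in\mathbb F_2^k$. It is symmetric and orthogonal.

\begin{proposition}\label{rigid}
Let $U$ be an orthogonal $N\times N$ matrix, and let $\Delta_1,\Delta_2,\Delta_3$ have entries $\pm1$; none of them is assumed symmetric. Consider the isometries $\theta_t(x)=U(x\circ\Delta_t)^TU$ of $M_N(\mathbb R)$.
\begin{enumerate}
\item[(i)] If $U=F$ and $\Delta_t=\sqrt NF$, then $\theta_3\theta_2\theta_1$ is the identity.
\item[(ii)] If $\Tr(\theta_3\theta_2\theta_1)=(1-o(1))N^2$ along a sequence of such data, then $\dist(\log_2N,\mathbb Z)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\theta_t(x)_{ij}=\sum_{i',j'}U_{ij'}U_{i'j}\Delta_t(i',j')x_{i'j'}$. Reading $t$ modulo $3$ and summing first over the column indices, we get
$$\Tr(\theta_3\theta_2\theta_1)=\sum_{i_1,i_2,i_3}T_1T_2T_3,\qquad T_t=\sum_j\Delta_t(i_t,j)\,U_{i_{t+1}j}\,U_{i_{t-1}j}.$$
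In case (i), each $T_t$ is the indicator of $i_1+i_2+i_3=0$. The trace is then $N^2$, so the isometry is the identity.

We prove (ii). For fixed $i_t$, the array $T_t$ is an orthogonal matrix in the other two indices. Hence $w=(T_1^2+T_2^2+T_3^2)/3$ satisfies $w\le1$ and $\sum w=N^2$. Define $\eta$ by $\sqrt{2\eta}=1/300$, and let $\mathcal T$ be the set of triples at which all three $|T_t|$ are at least $1-\eta$. Since $|T_1T_2T_3|^{2/3}\le w$, we have $|T_1T_2T_3|\le w$ everywhere, and $|T_1T_2T_3|\le(1-\eta)^{1/3}w$ outside $\mathcal T$. So $w$ has mass $o(N^2)$ outside $\mathcal T$, and $|\mathcal T|\ge(1-o(1))N^2$. By orthogonality, any two indices of a triple in $\mathcal T$ determine the third.

Let $u_i$ be the rows of $U$, and $g_i\in\mathcal G=\{\pm1\}^N$ the rows of $\Delta_1$. The group $\mathcal G$ acts on $\mathbb R^N$ by coordinatewise multiplication, preserving $\delta(u,v)=\min|u\pm v|$. The condition on $T_1$ gives
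\begin{equation}\label{act}
\delta(g_{i_1}u_{i_2},u_{i_3})\le1/300\qquad\text{for }(i_1,i_2,i_3)\in\mathcal T.
\end{equation}
Choose $i_0$ which is the second index of $(1-o(1))N$ triples of $\mathcal T$. Write these triples as $(i,i_0,\phi(i))$, $i\in I$, with $\phi$ injective. Then $\varrho(g,h)=\delta(gu_{i_0},hu_{i_0})$ is an invariant pseudometric on $\mathcal G$. The $g_i$, $i\in I$, are at mutual distance at least $\sqrt2-2/300>1$.

Only $o(N^2)$ triples of $\mathcal T$ lie outside $I\times\phi(I)\times\phi(I)$. Thus for all but $o(N^2)$ pairs $(i,i')\in I^2$ there is $i''\in I$ with $(i,\phi(i'),\phi(i''))\in\mathcal T$. Three applications of \eqref{act} give $\varrho(g_ig_{i'},g_{i''})\le1/100$. Lemma \ref{group} applies with $\gamma\to0$.
\end{proof}

\section{One matrix}

\subsection{The quartic model}
Fix a bounded even probability density $\varphi$, supported in $[-1,1]$ and bounded away from zero on $[-\frac12,\frac12]$. It may be smooth. Let $u$ have density $\varphi$, and let $\nu_\eps$ be the mixture, with equal weights, of the laws of
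$$1+\eps^2u\qquad\text{and}\qquad-1+\eps u .$$

\begin{theorem}\label{one}
Let $0<\alpha<1/2$. For all sufficiently small $\eps>0$, the polynomial
$$P(X)=\eps^{-4}\big(1-(X^2-1)^2\big)$$
is $(1,\alpha)$-resonant for $\nu_\eps$. In particular, the spectral measure of a Wigner matrix with law $\nu_\eps$ satisfies no large deviation principle at speed $N^2$.
\end{theorem}

The potential asks for $X^2=1$ up to an error $\eps^2$. The signs of $X$ must then be close to a Hadamard matrix. The negative entries fluctuate on the larger scale $\eps$, and these fluctuations must nearly anticommute with that matrix. Each independent linear condition costs a factor $\eps$, so we have to count these conditions.

\subsection{Two reflections}
Let $H$ be symmetric and orthogonal, let $\Delta$ be a pattern, and put $S=\Delta/\sqrt N$. Consider
$$\K x=HxH,\qquad\M x=x\circ\Delta,\qquad\Theta=\K\M .$$
Both $\K$ and $\M$ are self-adjoint involutions of $M_N(\mathbb R)$ which commute with the transposition $\mathsf T$. For a product $\Phi$ of them, the normalized trace of its restriction to $\Sym_N$ is
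$$\ts(\Phi)=\frac{\Tr\Phi+\Tr(\Phi\mathsf T)}{2d}.$$
For instance $\ts(\K)=((\Tr H)^2+N)/2d\ge0$.

\begin{lemma}\label{traces}
If $N\to\infty$ and $\|S-H\|_2\to0$, then $\ts(\M)$, $\ts(\Theta)$ and $\ts(\Theta^2)$ tend to $0$, and
$$\ts(\Theta^3)=N^{-2}\Tr\big((\Theta\mathsf T)^3\big)+o(1).$$
\end{lemma}

\begin{proof}
If $g$ is orthogonal and $f$ has rank one with $\|f\|_2=1$, then
\begin{equation}\label{rankone}
|\langle g,f\rangle|\le\|f\|_1=N^{-1/2}.
\end{equation}
Taking for $f$ the matrix with all entries $N^{-1/2}$, we get $N^{-2}\sum\Delta_{ij}=\langle S,f\rangle\to0$. Hence $\ts(\M)\to0$.

Let $E_{ij}$ be the matrix units multiplied by $\sqrt N$, an orthonormal basis of $M_N(\mathbb R)$. Let $H_i,S_i$ be the columns of $H,S$, and let $D_i$ be the diagonal sign matrix with diagonal $\sqrt NS_i$. Put
$$f_{ij}=\sqrt NS_iS_j^T,\qquad g_{ij}=D_iHD_j .$$
We have $\K E_{ij}=\sqrt NH_iH_j^T$, $\M f_{ij}=D_iSD_j$, and $N^{-1}\sum_i|H_i-S_i|^2\to0$. So $\|\K E_{ij}-f_{ij}\|_2$ and $\|\M\K E_{ij}-g_{ij}\|_2$ tend to zero on average over $(i,j)$.

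Let $\sigma$ be the identity or $\mathsf T$. For $k=1,2,3$, the number $N^{-2}\Tr(\Theta^k\sigma)$ is therefore, up to $o(1)$, the average of $\Delta_{ij}$ times, respectively,
$$\langle f_{ij},\sigma E_{ij}\rangle,\qquad\langle g_{ij},\sigma f_{ij}\rangle,\qquad\langle\K g_{ij},\sigma g_{ij}\rangle .$$
The first quantity is $\pm1/N$, and the second is small by \eqref{rankone}. It remains to show that the third is small on average when $\sigma$ is the identity. By cyclicity of the trace it then equals $\langle g_{ii},\K g_{jj}\rangle$. The Cauchy--Schwarz inequality for the tensors $\sum_ig_{ii}\otimes g_{ii}$ and $\sum_j\K g_{jj}\otimes\K g_{jj}$ gives
$$\sum_{i,j}\langle g_{ii},\K g_{jj}\rangle^2\le\sum_{i,j}\langle g_{ii},g_{jj}\rangle^2 .$$
Now $\langle g_{ii},g_{jj}\rangle=\langle D_iSD_i,D_jSD_j\rangle+o(1)=(S_i\cdot S_j)^2+o(1)$. This tends to zero on average, because the $H_i$ are orthonormal.
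\end{proof}

Let $E_\Delta=\{x\in\Sym_N:\M x=-x\}$ be the space of matrices supported on the negative entries of $\Delta$. In the situation of the lemma its dimension is $(\frac12+o(1))d$.

\begin{proposition}\label{sixth}
{\rm(i)} If $N=2^k$ and $H=S=F$, the restriction of $1+\K$ to $E_\Delta$ has rank $(\frac13+o(1))d$.

{\rm(ii)} There is $c=c(\alpha)>0$ such that, if $N\in\mathcal N_{1,\alpha}$ is large and $\|S-H\|_2\le c$, this restriction has at least $(\frac13+c)d$ singular values greater than $c$.
\end{proposition}

\begin{proof}
(i) By Proposition \ref{rigid}, $\Theta^3=1$ on $\Sym_N$. So $\K$ and $\M$ define a representation of the symmetric group on three letters. The kernel we look for is the isotypic component of the signature. Its dimension is $\frac d6(1+2\ts(\Theta)-3\ts(\M))=(\frac16+o(1))d$.

(ii) Otherwise there is a sequence of counterexamples with $N\to\infty$ and $c\to0$. Along it, $E_\Delta$ has a subspace of dimension at least $(\frac16-o(1))d$ on which $1+\K$, hence $\Theta-1$, has norm $o(1)$. On this subspace
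$$\Pi=\tfrac1{12}(1+2\Theta+2\Theta^2+\Theta^3)(1-\M)$$
differs from the identity by $o(1)$ in norm. Hence $\ts(\Pi^*\Pi)\ge\frac16-o(1)$. The operator $\Theta^k\M$ is conjugate to $\M$ for even $k$, and to $\K$ for odd $k$. Expanding, we find
\begin{align*}
36\,\ts(\Pi^*\Pi)&=5+8\ts(\Theta)+4\ts(\Theta^2)+\ts(\Theta^3)-9\ts(\M)-9\ts(\K)\\
&\le5+\ts(\Theta^3)+o(1).
\end{align*}
Thus $\ts(\Theta^3)\to1$. Lemma \ref{traces} and Proposition \ref{rigid}, with $\theta_t=\Theta\mathsf T$, now contradict $N\in\mathcal N_{1,\alpha}$.
\end{proof}

\subsection{Proof of Theorem \ref{one}}
Constants $C$ depend only on $\alpha$ and $\varphi$. Let $\Delta$ be the pattern of signs of $X$, which is uniformly distributed. Write
$$X=S+\eps u+\eps^2w,\qquad u\in E_\Delta,\quad w\in E_\Delta^\perp .$$
Given $\Delta$, the coordinates of $u$ and $w$ in these two subspaces are independent with density $\varphi$.

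\medskip
{\sl Lower bound.} Let $N=2^k$, and impose $S=F$, which has probability $2^{-d}$. Let $\mathcal C$ be the set of $u\in E_\Delta$ with coordinates in $[-\frac14,\frac14]$ and $\|u\|\le C$. By Lemma \ref{vol}(iv), it has Lebesgue measure at least $2^{-d-1}$. Let $W$ be the orthogonal complement, in $E_\Delta$, of the kernel of $1+\K$.

Cover the projection of $\mathcal C$ on $W$ by $(3/\eps)^{\dim W}$ balls of radius $\eps$. The part of $\mathcal C$ above one of these balls has measure at least $C^{-d}\eps^{\dim W}$. Subtract from this part one of its points. We obtain a set of the same measure, whose elements have coordinates in $[-\frac12,\frac12]$ and satisfy
$$\|u\|\le C,\qquad\|Fu+uF\|_2=\|(1+\K)u\|_2\le4\eps .$$
It has probability at least $C^{-d}\eps^{\dim W}$, by the lower bound on $\varphi$. Independently, $\|w\|\le C$ with probability at least $1/2$. On these events $\|X^2-1\|_2\le C\eps^2$, and $\|X\|\le2$ if $\eps$ is small. Since $\dim W=(\frac16+o(1))N^2$ by Proposition \ref{sixth}, we get, with $R=2$,
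\begin{equation}\label{lowone}
\pi^+\ge\eps^{-4}+\tfrac16\log\eps-C .
\end{equation}

{\sl Upper bound.} Let $N\in\mathcal N_{1,\alpha}$ be large, and put $\ell=|\log\eps|$. Outside the event
$$\Omega=\big\{\tr\min\big((X^2-1)^2,1\big)\le\eps^4\ell\big\}$$
we have $\tr P(X)_+\le\eps^{-4}+\log\eps$. It remains to bound the probability of $\Omega$.

Let $H_X$ be a symmetric orthogonal matrix with $X=H_X|X|$. On $\Omega$, a proportion at most $\eps^4\ell$ of the eigenvalues lies outside $[-\sqrt2,\sqrt2]$. As $\|X\|_2\le1+\eps$, the Cauchy--Schwarz inequality gives
$$\|X-H_X\|_1\le\delta:=3\eps^2\sqrt\ell .$$
Therefore $\|X-H_X\|_2^2=\|X\|_2^2+1-2\|X\|_1\le3\eps+2\delta$.

Condition on $\Delta$ and $w$, and fix a point $X_0\in\Omega$ with these data, if there is one. Put $H=H_{X_0}$. For small $\eps$ we have $\|S-H\|_2\le c$, so Proposition \ref{sixth}(ii) applies. For another such point $X$, let
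$$y=X-X_0=\eps(u-u_0),\qquad h=H_X-H .$$
Then $\|y\|_2\le2\eps$, $\|h\|\le2$ and $\|h-y\|_1\le2\delta$. Hence
$$\|h\|_2^2=\langle h,y\rangle+\langle h,h-y\rangle\le2\eps\|h\|_2+4\delta,$$
and so $\|h\|_2^2\le C\delta$. From $(H+h)^2=1$ we get $\|Hh+hH\|_1=\|h\|_2^2$. It follows that
$$\|(1+\K)(u-u_0)\|_1\le C\rho,\qquad\rho:=\delta/\eps .$$

By Lemma \ref{vol}(ii), the possible values of $u$ fall into $C^d$ pieces, on each of which $(1+\K)u$ stays in a ball of radius $C\rho$. Let $k\ge(\frac13+c)d$ be the number of singular values greater than $c$. The projection of a piece on the corresponding singular vectors has diameter at most $C\rho$. Since $\|u\|_2\le1$, the piece is covered by $(3/\rho)^{\dim E_\Delta-k}$ balls of radius $C\rho$. By Lemma \ref{vol}(iii), each ball has probability at most $(C\rho)^{\dim E_\Delta}$. We conclude that $\PP_N(\Omega)\le C^d\rho^{(1/3+c)d}$, and
$$\pi^-\le\eps^{-4}+\big(\tfrac16+\tfrac c2\big)\log\eps+C\log\ell .$$
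Comparing with \eqref{lowone}, we see that $\pi^+-\pi^-\to\infty$ as $\eps\to0$. \qed

\section{Several matrices and failure of additivity}

\subsection{Motivation and statement}
The law $\nu_\eps$ was designed to tie a continuous variable to a pattern of signs. With several matrices this can be done by the potential instead. We first produce signs by a mean field interaction. We then use them as the binary digits of continuous variables, and express entrywise multiplication by a linear relation.

We say that $\nu$ is \emph{light tailed} if it is not a Dirac mass and $\int e^{hx^2}d\nu(x)<\infty$ for every $h>0$.

\begin{theorem}\label{several}
Let $\nu$ be symmetric and light tailed. For every $r\ge2$ and $0<\alpha<1/2$, there are $n$ and a polynomial in $n$ variables which is $(r,\alpha)$-resonant for $\nu$.
\end{theorem}

Voiculescu \cite{V2} passes to an ultrafilter in order to prove that free entropy is additive for free tuples. In the present setting the $\limsup$ variant is indeed not additive.

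\begin{corollary}
For such $\nu$ there are states $\tau_2,\tau_3$ of finite entropy such that every state $\sigma$ with marginals $\tau_2$ and $\tau_3$, in particular their free product, satisfies
$$\chi_\nu(\sigma)\le\chi_\nu(\tau_2)+\chi_\nu(\tau_3)-1 .$$
\end{corollary}

\begin{proof}[Proof of corollary]
Let $\tau_r$ be given by Proposition \ref{cons}(3), with $\alpha=1/5$. For each $R$, a diagonal argument gives $\omega$ with $\chi_{\nu,R}(\sigma)=\chi^\omega_{\nu,R}(\sigma)$. By independence, this is at most $\chi^\omega_\nu(\tau_2)+\chi^\omega_\nu(\tau_3)$. Since $\dist(\log_2(3/2),\mathbb Z)>2/5$, the sets $\mathcal N_{2,1/5}$ and $\mathcal N_{3,1/5}$ cover all sizes. One of them belongs to $\omega$.
\end{proof}

\subsection{Producing signs}
The next lemma describes the low temperature phase of a generalized Curie--Weiss model, cf.\ \cite{EN}. Let $\bar x$ be the mean of $m$ independent variables with law $\nu$.

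\begin{lemma}\label{CW}
There are $h_0,x_0>0$ with the following property. Put $z=\bar x/x_0$ and $\beta=mh_0x_0^2/2$, and let $\E_m$ be the expectation after tilting by $e^{2\beta z^2}$. Then, for every $\zeta>0$,
$$\lim_{m\to\infty}\E_m\,e^{\zeta(|z|-1)^2}=1 .$$
\end{lemma}

\begin{proof}
Let $I$ be the Cram\'er transform of $\nu$. It is even and finite near $0$, and $I(x)\ge hx^2-\log\int e^{hy^2}d\nu(y)$ for every $h>0$. So $g(h)=\max_x(hx^2-I(x))$ is finite, convex, and positive for large $h$. Choose a point $h_0$ where $g$ is positive and differentiable. Every maximizer is nonzero and satisfies $x^2=g'(h_0)$, so there are exactly two, $\pm x_0$.

The tilt is $e^{mh_0\bar x^2}$, and $\E\,e^{mh\bar x^2}\le(\int e^{hy^2}d\nu)^m$ by convexity. By the theorems of Cram\'er and Varadhan \cite{DZ}, $|z|\to1$ in probability under the tilted laws. Finally, for $m\ge\zeta$,
$$\E_me^{\zeta\bar x^2}\le(\E_me^{m\bar x^2})^{\zeta/m}\le\Big(\int e^{(h_0+1)y^2}d\nu\Big)^\zeta .$$
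This gives the required uniform integrability.
\end{proof}

\subsection{A linear test}
Given symmetric matrices $D,H_2,\dots,H_r$, put
$$H=H_2,\qquad p=\tfrac12(1+D),\qquad q=HpH,\qquad D'=2q-1 .$$
We call \emph{frame relations} the expressions
\begin{equation}\label{frame}
D^2-1,\qquad H_a^2-1\quad(2\le a\le r),\qquad pq,\qquad p+\sum_{a=2}^rH_apH_a-1 .
\end{equation}
Given also patterns $\Delta_1,\dots,\Delta_5$, let $\Theta_t(x)=H(x\circ\Delta_t)H$, and define a linear map on $\Sym_N$ by
$$L(x)=\big(p(\Theta_3\Theta_2\Theta_1x-x)q,\ \ x\circ\Delta_4-DxD,\ \ x\circ\Delta_5-D'xD'\big).$$

For $N=r2^k$ we write $M_N=M_r\otimes M_{2^k}$ and define the \emph{standard data} as follows. We take $D=(2e_{11}-1)\otimes1$ and $H_a=\sigma_a\otimes F$, where $\sigma_a$ is the matrix of the transposition $(1\,a)$. Every block of $\Delta_1=\Delta_2=\Delta_3$ equals $2^{k/2}F$. Finally $\Delta_4(i,j)=D_{ii}D_{jj}$ and $\Delta_5(i,j)=D'_{ii}D'_{jj}$. For these data the frame relations vanish, and $L=0$ by Proposition \ref{rigid}(i).

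\begin{lemma}\label{test}
There is $c=c(r,\alpha)>0$ with the following property. Let $N\in\mathcal N_{r,\alpha}$ be large, let $D$ and the $H_a$ have norm at most $2$, and let the frame relations have $\|\cdot\|_2$ norm at most $c$. Then, for any patterns, $L$ has at least $cd$ singular values greater than $c$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples with $N\to\infty$ and $c\to0$. Since $L$ is uniformly bounded, $\E\|L(G)\|_2^2\to0$. The second component of $L$ gives
$$1+o(1)=\E\tr\big((G\circ\Delta_4)DGD\big)=\frac1{N^2}\sum_{i,j}\Delta_4(i,j)\big(D_{ii}D_{jj}+D_{ij}^2\big).$$
Hence $N^{-1}\sum|D_{ii}|\ge1-o(1)$. As $\|D\|_2\to1$, the matrix $D$ is within $o(1)$ of a diagonal sign matrix. The same holds for $D'$.

The frame relations show that $\tr p$ and $\tr q$ tend to $1/r$, and that $pq\to0$. So $p$ and $q$ are within $o(1)$ of the coordinate projections on disjoint sets $I,J$ of size $N'=\lfloor N/r\rfloor$. Also $Hp-qH\to0$ and $H^2-1\to0$. By polar decomposition, $H$ is within $o(1)$ of a bounded symmetric matrix which preserves $\mathbb R^{I\cup J}$ and acts on it as $\left(\begin{smallmatrix}0&U\\U^T&0\end{smallmatrix}\right)$, with $U$ orthogonal.

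These replacements preserve $\E\|L(G)\|_2^2\to0$. Indeed all the maps involved are uniformly bounded, and the normalized Hilbert--Schmidt norm of $x\mapsto axa'$ on $M_N(\mathbb R)$ is $\|a\|_2\|a'\|_2$. After the replacements, $\Theta_t$ acts on the $I\times J$ block as the map $\theta_t$ of Proposition \ref{rigid}. The entries of this block of $G$ are independent and identically distributed, so the first component of $L$ gives $\Tr(\theta_3\theta_2\theta_1)=(1-o(1))N'^2$. Thus $\dist(\log_2N',\mathbb Z)\to0$, a contradiction.
\end{proof}

\subsection{The polynomial}
It depends on three large parameters $b,\lambda,m$, chosen in this order. Let $s=15b+10+2^{r(r+1)/2}$ and $n=sm$. Split the $n$ variables into $s$ groups of size $m$, and let $Z_i$ be the mean of the $i$th group divided by $x_0$. We give the $Z_i$ the following names:
\begin{itemize}
\item the \emph{background} variables $B_\Gamma$, one for each $r\times r$ pattern $\Gamma$, and $W_t,W_t'$ for $1\le t\le5$;
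\item the \emph{digits} $Y_{tl},Y'_{tl},Y''_{tl}$, for $1\le t\le5$ and $1\le l\le b$.
\end{itemize}
The patterns span $\Sym_r$. For $A\in\Sym_r$ we can therefore fix a real linear combination $B(A)$ of the $B_\Gamma$ which takes the value $A\otimes F$ when $B_\Gamma=r^{-1/2}\Gamma\otimes F$. Define self-adjoint polynomials
$$H_a=B(\sigma_a),\qquad D=\tfrac12\big(B(2e_{11}-1)B(1)+B(1)B(2e_{11}-1)\big),$$
$$x_t=\sum_{l=1}^b2^{-l}Y_{tl},\qquad x'_t=\sum_{l=1}^b2^{-l}Y'_{tl}.$$
Let $\mathcal U$ consist of the frame relations \eqref{frame} and the polynomials
\begin{equation}\label{gate}
Y_{tl}+Y'_{tl}+W_t+W'_t-2Y''_{tl}.
\end{equation}
The sum of four signs is $\pm2$ exactly when their product is $-1$. So, for matrices with coordinates $\pm1$, the vanishing of \eqref{gate} determines $Y''_{tl}$ and says that $Y'_{tl}=Y_{tl}\circ\Delta_t$, where $\Delta_t=-N\,W_t\circ W'_t$. Let $\mathcal V$ consist of the seven polynomials
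$$x_2-Hx_1'H,\qquad x_3-Hx_2'H,\qquad p(Hx_3'H-x_1)q,$$
$$x_4-x_1,\qquad x_5-x_1,\qquad x_4'-Dx_4D,\qquad x_5'-D'x_5D'.$$
With $\beta$ as in Lemma \ref{CW}, set
$$V=\frac1s\sum_iZ_i^4+\lambda\sum_{u\in\mathcal U}u^*u+4^b\sum_{v\in\mathcal V}v^*v,\qquad P=\beta\Big(1+\sum_iZ_i^2\Big)-V .$$
The quartic terms make $P$ bounded above.

\subsection{Proof of Theorem \ref{several}}
Constants $C$ depend only on $r$ and $\alpha$. Let $\QQ$ be the measure $\PP_N$ tilted by $\exp(\beta N\Tr(1+\sum Z_i^2))$. Its normalizing constant factorizes over the coordinates, so it equals $e^{(\kappa+o(1))N^2}$ for some $\kappa$.

Under $\QQ$ the coordinates of the $Z_i$ are independent, and those off the diagonal have the tilted law of Lemma \ref{CW}. Each coordinate of $Z_i$ comes from a vector of $m$ coordinates of $X$. Since $\nu$ is symmetric, we may write this vector as a uniform sign times an independent vector with nonnegative sum, which we call its \emph{modulus}. Let $S_i$ be the matrix whose coordinates are these signs.

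\medskip
{\sl Lower bound.} Let $N=r2^k$, and take the standard data. We construct a random value of the tuple $S=(S_i)$. Put $B_\Gamma=r^{-1/2}\Gamma\otimes F$. Let $W_t$ have uniform independent signs as coordinates, and let $W_t'=-W_t\circ\Delta_t$. The five matrices
$$G_1=G_4=G_5=G,\qquad G_2=\Theta_1G,\qquad G_3=\Theta_2G_2$$
all have the GOE distribution. Round each coordinate of $G_t/b$ to the nearest number of the form $\sum_{l=1}^b\pm2^{-l}$. This defines the $Y_{tl}$, and we define $Y'_{tl},Y''_{tl}$ so that \eqref{gate} vanishes.

All of $\mathcal U$ then vanishes. The elements of $\mathcal V$ would vanish without the rounding, and $\E\|x_t-G_t/b\|_2^2\le C4^{-b}$. Rounding is an odd function, so each of $Y_{tl},Y'_{tl},W_t,W'_t$ is a Wigner matrix of uniform signs, and has norm at most $3$ with probability tending to one \cite{AGZ}. Thus, for large $N$, with probability at least $1/2$,
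\begin{equation}\label{good}
\|S\|\le C,\qquad u(S)=0\quad(u\in\mathcal U),\qquad\|v(S)\|_2\le C2^{-b}\quad(v\in\mathcal V).
\end{equation}
Any given value of $x_1$ has probability at most $(Cb2^{-b})^d$. Hence at least $\frac12(2^b/Cb)^d$ of the $2^{sd}$ values of $S$ satisfy \eqref{good}.

Condition $\QQ$ on such a value. Off the diagonal, the mean of $Z_i-S_i$ is $(\E_m|z|-1)S_i$, and its fluctuations have small $L^4$ norm when $m$ is large. The diagonal part tends to zero in norm, in probability, as $N\to\infty$. By Lemma \ref{vol}(iv), we can make $\max_i\|Z_i-S_i\|$ as small as we wish, with probability at least $3/4$, by taking $m$ large. For $m$ large in terms of $b$ and $\lambda$, this gives $\tr V\le C$.

Likewise each matrix of $X$ is, off the diagonal, a fixed multiple of some $S_i$ plus a matrix with independent centered coordinates. So $\|X\|\le R$ with probability at least $3/4$, for some $R$ independent of $N$. As $d\sim N^2/2$ and $s\le15b+C$, we obtain
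\begin{equation}\label{lowseveral}
\pi^+\ge\kappa-7b\log2-C\log b .
\end{equation}

{\sl Upper bound.} Let $N\in\mathcal N_{r,\alpha}$ be large, and let $e$ be the spectral projection of $P(X)$ for $(0,\infty)$. Then $\tr P(X)_+=\beta\tr(1+\sum Z_i^2)-\mathcal D$, where
$$\mathcal D=\beta\tr\Big((1-e)\Big(1+\sum Z_i^2\Big)\Big)+\tr(eV)\ge0 .$$
For $\eta>0$ consider the event $\Omega=\{\mathcal D\le s,\ \max_i\|Z_i-S_i\|_2\le\eta\}$. By Lemma \ref{CW} and the exponential Chebyshev inequality, $\QQ(\max_i\|Z_i-S_i\|_2>\eta)\le e^{-sN^2}$ if $m$ is large in terms of $s$ and $\eta$, and then $N$ is large. Therefore
\begin{equation}\label{split}
\E\,e^{N\Tr P(X)_+}\le e^{(\kappa+o(1))N^2}\big(\QQ(\Omega)+2e^{-sN^2}\big).
\end{equation}

We call a quantity \emph{small} if, for fixed $b$, it tends to zero as $\lambda,\beta\to\infty$ and $\eta\to0$, uniformly on $\Omega$ and in $N$. The bound $\mathcal D\le s$ shows that $\tr(1-e)$, $\|Z_i(1-e)\|_2$ and $\|ue\|_2$, for $u\in\mathcal U$, are small. It also gives
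$$\|Z_ie\|_4^4\le\|Z_i^2e\|_2^2\le s^2,\qquad\|ve\|_2\le\sqrt s\,2^{-b}\quad(v\in\mathcal V).$$

We first remove the projection $e$ from these estimates. Let $\hat D,\hat H_a$ be obtained from $D,H_a$ by replacing the eigenvalues outside $[-2,2]$ by $0$. They depend only on the background variables. Since $\|(D^2-1)e\|_2$ and $\tr(1-e)$ are small, $D-\hat D$ has small normalized rank, and so does $H_a-\hat H_a$.

For $w\in\mathcal U\cup\mathcal V$, let $\hat w$ be the same expression formed with $\hat D,\hat H_a$. Then $w-\hat w$ has small normalized rank. So there is a projection $f\le e$, with $\tr(1-f)$ small, such that $\hat wf=wf$. Now $\hat w$ is either bounded, or linear in the digits with bounded coefficients. Writing $Z_i=Z_i(1-e)+Z_ie$, we get $\hat w=w_1+w_2$, where $\|w_1\|_2$ is small and $\|w_2\|_4$ is bounded in terms of $b$. Hence
$$\|\hat w\|_2\le\|we\|_2+\|w_1\|_2+\|w_2\|_4\,(\tr(1-f))^{1/4},$$
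and the last two terms are small.

Condition on all the moduli and on the signs of the background variables, and assume that $\Omega$ remains possible. This fixes $\hat D$ and $\hat H_a$, which satisfy the hypothesis of Lemma \ref{test}. It also fixes the patterns $\Delta_t$, defined as minus the product of the signs of $W_t$ and $W_t'$. Let $\Theta_t$ and $L$ be the associated maps. The $15bd$ signs of the digits are still independent and uniform, and we count their values compatible with $\Omega$.

The expressions \eqref{gate}, evaluated at $S$, have small norm. Their coordinates are integers, so all but a small proportion of them vanish. Given the signs of the $Y_{tl}$, there are thus at most $2^d$ choices for the signs of all the $Y'_{tl},Y''_{tl}$.

Let $\xi_t=x_t(S)$. These five matrices determine the signs of the $Y_{tl}$, and $2^b\xi_t$ has integer coordinates. Both $\|x_t-\xi_t\|_2$ and $\|x_t'-\xi_t\circ\Delta_t\|_2$ are small. The bounds on $\hat v$, $v\in\mathcal V$, then show that
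$$\xi_2-\Theta_1\xi_1,\qquad\xi_3-\Theta_2\xi_2,\qquad\xi_4-\xi_1,\qquad\xi_5-\xi_1,\qquad L(\xi_1)$$
all have norm at most $C\sqrt s\,2^{-b}$. Since $\|\xi_1\|_2\le1$, Lemmas \ref{test} and \ref{vol}(i) place $\xi_1$ in a union of $(3\cdot2^b)^{(1-c)d}$ balls of radius $C\sqrt s\,2^{-b}$. Given $\xi_1$, each other $\xi_t$ lies in one ball of such a radius. By Lemma \ref{vol}(iii),
$$\QQ(\Omega)\le2^{-15bd}\,2^{(1-c)bd}\,(C\sqrt s)^{5d}.$$
With \eqref{split} this gives
$$\pi^-\le\kappa-\big(7+\tfrac c2\big)b\log2+C\log b .$$

Comparing with \eqref{lowseveral}, we get $\pi^+-\pi^-\ge\frac c2b\log2-C\log b$. Choose $b$ so that this is at least $1$. Then choose $\lambda$ and $\eta$ as required by the upper bound, and finally $m$ large enough for both bounds. \qed

\section{Variants and extensions}\label{variants}

\subsection{Laws which are not symmetric}
If $\nu$ is any light tailed law, the difference of two independent Wigner matrices with law $\nu$ is a Wigner matrix with a symmetric light tailed law. Substituting such differences in the polynomial of Theorem \ref{several}, we obtain conclusions (1) and (2) of Proposition \ref{cons} for $\nu$. They hold in particular for adjacency matrices of independent Erd\H os--R\'enyi graphs with loops, at any fixed density in $(0,1)$.

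\subsection{Extremal states}
For symmetric light tailed $\nu$, the state in Proposition \ref{cons}(3) can be taken to be a factor state. Add two Wigner matrices which do not appear in $P$. With probability tending to one they have bounded norm, and they are asymptotically free from any given bounded convergent sequence of matrices \cite[Theorem 5.4.5]{AGZ}. So the free product of $\tau$ with two free semicircular variables, of the same variance as $\nu$, has the same entropy $\chi_\nu$ as $\tau$. The upper bound by $\pi^--\tau(P)$ is unchanged, and this free product is a factor state.

\subsection{The remaining cases}
Our method does not apply to Gaussian entries. Their Cram\'er transform is quadratic, so the analogue of Lemma \ref{CW} fails. Theorem \ref{several} does apply to a Gaussian law conditioned to $[-T,T]$, however large $T$ is. A proof that Voiculescu's entropy is a limit would thus have to use a property which this conditioning destroys. We also do not know whether the spectral measure of a single Bernoulli matrix satisfies a large deviation principle.

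\end{document}
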